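# Toric degenerations of all Richardson varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Morier-Genoud proved that Richardson varieties degenerate to unions of toric varieties. We prove that every Richardson variety degenerates to an *irreducible normal* toric variety. The same holds for every projected Richardson variety, in particular for every positroid variety, and in every symmetrizable Kac–Moody type. The polytope of the limit is given by explicit linear inequalities. In the same family, all smaller Richardson varieties degenerate to reduced unions of toric strata.

## 1. Introduction

### 1.1. Known results

Caldero [Ca] degenerated flag varieties and Schubert varieties to the toric varieties of string polytopes. Morier-Genoud [MG, Thm. 3.7] showed that in these families a Richardson variety degenerates to a union of toric varieties. The union is reducible in general, already for $SL_3$.

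The later general results also have possibly reducible limits. Fujita [Fu] extended her theorem to the toric degenerations of $G/B$ that Fujita and Oya [FO] attach to cluster seeds. Chang, Enugandla and Hlavinka [CEH] proved in 2026 that positroid varieties degenerate to reduced unions of toric strata of the Gelfand–Tsetlin toric variety.

Irreducible limits were known for Schubert varieties [Ca, FO] and for special families in type A, including Richardson varieties in Grassmannians ([MG, Prop. 3.8], [BCM]). The cluster structures on open Richardson varieties [CGGLSS, GLS], combined with theta bases [GHKK, CMMM], suggest another route to irreducible limits. I do not know of a work that carries it out for all closed Richardson varieties. No cluster theory is used here.

### 1.2. Setting

Let $\mathfrak g=\mathfrak n^-\oplus\mathfrak h\oplus\mathfrak n^+$ be a complex symmetrizable Kac–Moody algebra, for instance a semisimple Lie algebra. It has Chevalley generators $E_i,F_i$, simple roots $\alpha_i$, simple coroots $\alpha_i^\vee$ and Weyl group $W$. Choose integral weights $\varpi_i$ and elements $\varpi_i^\vee\in\mathfrak h$ with $\langle\alpha_j^\vee,\varpi_i\rangle=\langle\varpi_i^\vee,\alpha_j\rangle=\delta_{ij}$. Put
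$$\Lambda^+=\bigoplus_i\mathbb N\varpi_i,\qquad \rho=\sum_i\varpi_i,\qquad Q^+=\bigoplus_i\mathbb N\alpha_i .$$
A weight $\lambda=\sum\lambda_i\varpi_i\in\Lambda^+$ is *regular* if all $\lambda_i>0$. Let $V(\lambda)$ be the irreducible module of highest weight $\lambda$, with extremal vectors $u_{x\lambda}$ for $x\in W$.

Let $G$ be the minimal Kac–Moody group [Ku], with torus $T$ and opposite Borel subgroups $B,B^-$. For $v\le w$ put
$$X_w=\bigcup_{x\le w}BxB/B,\qquad X^v=\bigcup_{x\ge v}B^-xB/B,\qquad X_w^v=X_w\cap X^v .$$
Let $\Pi_w^v(\lambda)\subset\mathbb P(V(\lambda))$ be the image of $X_w^v$ under $gB\mapsto[gu_\lambda]$. For regular $\lambda$ it is the Richardson variety $X_w^v$ itself. In general it is a projected Richardson variety, and all positroid varieties are of this form [KLS].

Let $A=\bigoplus_{\lambda\in\Lambda^+}A(\lambda)$, where $A(\lambda)$ is the restricted dual of $V(\lambda)$. The product is dual to the embeddings
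$$\iota:V(\lambda+\mu)\to V(\lambda)\otimes V(\mu),\qquad u_{\lambda+\mu}\mapsto u_\lambda\otimes u_\mu .$$
Let $R$ be the multihomogeneous coordinate ring of $X_w^v$, that is, the quotient of $A$ by the span of the homogeneous elements vanishing on $X_w^v$.

### 1.3. The polytopes

Fix $v\le w$ and any reduced word $(i_1,\dots,i_\ell)$ for $w$. Put
$$v_0=v,\qquad v_k=\min(v_{k-1},s_{i_k}v_{k-1}),\qquad K=\{k:v_k\ne v_{k-1}\}.$$
Then $v_\ell=e$, and $K$ is the set of positions of the leftmost reduced subword for $v$. Define $r\in\mathbb N^\ell$ by
$$r_k=\langle\alpha_{i_k}^\vee,v_k\rho\rangle\quad(k\in K),\qquad r_k=0\quad(k\notin K).$$
For $a\in\mathbb R^\ell$ put $\alpha(a)=\sum_ka_k\alpha_{i_k}$, and define $c(\lambda,a)\in\mathbb R^\ell$ by
$$c_k(\lambda,a)=\lambda_{i_k}-a_k-\sum_{j>k}\langle\alpha_{i_k}^\vee,\alpha_{i_j}\rangle a_j .$$
These are the linear forms in Morier-Genoud's formula for the Schützenberger involution. Since $v_k\rho=\rho-\sum_{j>k}r_j\alpha_{i_j}$, we have
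$$v\rho=\rho-\alpha(r),\qquad c_k(\rho,r)=0\ \ (k\in K),\qquad c_k(\rho,r)>0\ \ (k\notin K).\tag{1}$$

Let $\mathfrak g^\vee$ be the Langlands dual algebra, with generators $\check E_j,\check F_j$. Let $\xi_i$ be a highest weight vector of its irreducible module of highest weight $\varpi_i^\vee$. Following [BZ], a *trail of type $i$* is a pair $\pi=(i,n)$ with $n\in\mathbb N^\ell$ and
$$\check F_{i_\ell}^{\,n_\ell}\cdots\check F_{i_1}^{\,n_1}\xi_i\ne0 .$$
There are finitely many trails, because the $\check F_j$ act locally nilpotently. Each trail gives two linear forms,
$$n_\pi(c)=\sum_kn_kc_k,\qquad d_\pi(a)=\langle\varpi_i^\vee,\alpha(a)\rangle+n_\pi(c(0,a)).$$
Call $\pi$ *tight* if $d_\pi(r)=0$.

**Definition.** Let $\Delta(\lambda)$ be the set of $a\in\mathbb R^\ell$ such that
$$c_k(\lambda,a)=0\ \text{ for }k\in K,\qquad d_\pi(a)\ge0\ \text{ and }\ n_\pi(c(\lambda,a))\ge0\ \text{ for every tight trail }\pi .$$
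Put $\Gamma=\{(\lambda,a)\in\Lambda^+\times\mathbb Z^\ell:a\in\Delta(\lambda)\}$.

Thus $\Gamma$ is the set of lattice points of a rational polyhedral cone, so it is a finitely generated saturated semigroup. The equations express the $a_k$ with $k\in K$ integrally in terms of $\lambda$ and the other $\ell(w)-\ell(v)$ coordinates. For $v=e$ we recover the string polytopes of $X_w$.

### 1.4. Results

Order $\mathbb Z^\ell$ lexicographically.

**Theorem A.** *The nonzero images in $R$ of the dual canonical basis form a basis of $R$. It can be indexed as $\{\theta_{\lambda,a}:(\lambda,a)\in\Gamma\}$ so that $\theta_{\lambda,a}$ is dual to a vector of weight $\lambda-\alpha(a)$ in $V(\lambda)$, and*
$$\theta_{\lambda,a}\,\theta_{\mu,a'}\in\theta_{\lambda+\mu,\,a+a'}+\sum_{a''<a+a'}\mathbb Z\,\theta_{\lambda+\mu,\,a''}.\tag{2}$$

So $R$ has a valuation with one-dimensional leaves, value semigroup $\Gamma$ and Newton–Okounkov bodies $\Delta(\lambda)$. These sets are bounded: their recession cone $\Delta(0)$ is rational and, since $R(0)=\mathbb C$, has only one lattice point.

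**Theorem B.** *Let $v\le w$ and $0\ne\lambda\in\Lambda^+$.*

1. *There is a flat projective $T$-equivariant family over $\mathbb A^1$ whose fibres over nonzero points are isomorphic to $\Pi_w^v(\lambda)$. Its fibre over $0$ is the irreducible normal toric variety of the rational polytope $\Delta(\lambda)$.*
2. *In this family, every $\Pi_{w'}^{v'}(\lambda)$ with $v\le v'\le w'\le w$ degenerates to a reduced union of torus orbit closures.*
3. *The family and these subfamilies are defined and flat over $\mathbb Z[t]$.*

Part (1) is the main new statement. The case $v=e$, $w=w_0$ of part (2) recovers Morier-Genoud's theorem. The family depends on $v$ and $w$, and we do not claim that it extends to a toric degeneration of $G/B$.

**Example.** Take $SL_3$ and the word $(1,2,1)$. The trails are as follows.

| type | 1 | 1 | 1 | 1 | 2 | 2 | 2 |
|---|---|---|---|---|---|---|---|
| $n$ | 000 | 001 | 100 | 110 | 000 | 010 | 011 |
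| $d_\pi$ | $a_1+a_3$ | $a_1$ | $a_2-a_3$ | $0$ | $a_2$ | $a_3$ | $0$ |

For $v=s_1$ we have $K=\{1\}$ and $r=(1,0,0)$, so the last five trails are tight. Hence $\Delta(\lambda)$ is the trapezoid
$$a_1=\lambda_1+a_2-2a_3,\qquad 0\le a_3\le a_2\le\lambda_1+\lambda_2,\qquad a_2-a_3\le\lambda_2 .$$
For the same word, this surface breaks into two components in [MG, §3.6], where it is called $X^{s_1s_2}$. Note that $a_1$ can be negative, so our coordinates are not ordinary string coordinates.

### 1.5. Method

The string valuation of $X_w$ does not descend to a valuation on the quotient ring $R$, but it does restrict to subrings. We multiply a section on $X_w^v$ by a large power of the extremal coordinate at $v$, and extend it to a section on $X_w$ invariant under a unipotent group. We then take the string valuation of the extension (§§3–4). A tropical formula determines the set of values (§§5–6).

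Describing functions on *open* Richardson varieties by unipotent invariants is an idea of Leclerc [Le]. It is developed in [KKOP, Bi], where leftmost subwords also appear. Section 5 uses the geometric lifting method of [BZ, BK].

## 2. Crystals and string data

### 2.1. Facts used

Let $\mathcal B(\lambda)$ and $\mathcal B(\infty)$ be Kashiwara's crystals, with highest elements $u_\lambda$ and $u_\infty$. For $b\in\mathcal B(\lambda)$, let $\mathsf G(b)$ be the canonical basis vector and $b^*\in A(\lambda)$ the dual basis vector. The $b^*$ have integer structure constants. We normalize each $u_{x\lambda}$ to be a canonical basis vector, and use the same symbol for its crystal element.

For $f\in A(\lambda)$, let $\operatorname{supp}f$ be the set of $b$ such that $b^*$ occurs in $f$. The algebra $\mathfrak g$ acts on $A$ on the right, by the derivations $(f\cdot X)(u)=f(Xu)$. We use the following results of Kashiwara.

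**(F1)** [K1] On $b\otimes b'$, the operator $\tilde f_i$ acts on $b$ if $\varphi_i(b)>\varepsilon_i(b')$, and on $b'$ otherwise. Moreover
$$\varepsilon_i(b\otimes b')\ge\varepsilon_i(b),\qquad \varphi_i(b\otimes b')=\max\bigl(\varphi_i(b'),\ \varphi_i(b)+\langle\alpha_i^\vee,\operatorname{wt}b'\rangle\bigr).$$
We identify $\mathcal B(\lambda+\mu)$ with the component of $u_\lambda\otimes u_\mu$ in $\mathcal B(\lambda)\otimes\mathcal B(\mu)$.

**(F2)** [K1, Thm. 5] There is a map $\mathcal B(\infty)\to\mathcal B(\lambda)\cup\{0\}$ that sends $u_\infty$ to $u_\lambda$ and commutes with the $\tilde f_i$. The elements with nonzero image map bijectively to $\mathcal B(\lambda)$. On them the map preserves $\varepsilon_i$, adds $\lambda$ to the weight, and adds $\lambda_i$ to $\varphi_i$.

**(F3)** [K2, §5] For $\varepsilon=\varepsilon_i(b)$, we have $b^*\cdot F_i^{\varepsilon}/\varepsilon!=(\tilde e_i^{\,\varepsilon}b)^*$ and $b^*\cdot F_i^{\varepsilon+1}=0$.

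**(F4)** ([K3, Prop. 3.2.3 and §4]; see also [K4, §8.2].) The modules
$$V_x(\lambda)=U(\mathfrak n^+)u_{x\lambda},\qquad V^x(\lambda)=U(\mathfrak n^-)u_{x\lambda},$$
and their quantum analogues, are spanned by canonical basis vectors. The index sets $\mathcal B_x(\lambda)$ and $\mathcal B^x(\lambda)$, with $0$ adjoined, are stable under all $\tilde e_i$ and all $\tilde f_i$ respectively. If $s_ix>x$, then
$$\mathcal B_{s_ix}(\lambda)=\bigcup_{n\ge0}\tilde f_i^{\,n}\mathcal B_x(\lambda)\setminus\{0\},\qquad \mathcal B^x(\lambda)=\bigcup_{n\ge0}\tilde e_i^{\,n}\mathcal B^{s_ix}(\lambda)\setminus\{0\}.$$
There are analogous subsets $\mathcal B_x(\infty)\subset\mathcal B(\infty)$.

**(F5)** [K3, Thm. 2.2.1] Let $\mathcal E_j=\{(x)_j:x\in\mathbb Z\}$ be the elementary crystal. The element $(x)_j$ has weight $x\alpha_j$, and $\varphi_j=-\varepsilon_j=x$, $\tilde f_j(x)_j=(x-1)_j$, and $\varphi_i=\varepsilon_i=-\infty$ for $i\ne j$. There is a strict embedding $\mathcal B(\infty)\to\mathcal B(\infty)\otimes\mathcal E_j$ with $u_\infty\mapsto u_\infty\otimes(0)_j$.

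**(F6)** [K5, Thm. 3.1] For $n\ge1$ there is a map $S_n:\mathcal B(\lambda)\to\mathcal B(n\lambda)$ that multiplies $\operatorname{wt},\varepsilon_i,\varphi_i$ by $n$ and satisfies $S_n\tilde f_i=\tilde f_i^{\,n}S_n$.

### 2.2. String data

Given $b\in\mathcal B(\lambda)$, put
$$b_0=b,\qquad a_k=\varepsilon_{i_k}(b_{k-1}),\qquad b_k=\tilde e_{i_k}^{\,a_k}b_{k-1}.$$
By (F4), $b\in\mathcal B_w(\lambda)$ if and only if $b_\ell=u_\lambda$. In that case $b$ is determined by its *string datum* $\operatorname{str}(b)=a$. The same holds for $\mathcal B_w(\infty)$. For example, $\operatorname{str}(u_{v\rho})=r$.

For an integer $c$, define
$$L_i^c\,b=\tilde f_i^{\,\max(0,\,\varphi_i(b)-c)}\,b .$$
This operator applies $\tilde f_i$ until $\varphi_i\le c$. On highest weight crystals $\mathcal B(\lambda)$ we only use $c\ge0$, so the result is nonzero. For $c\in\mathbb Z^\ell$ put $L^c=L_{i_1}^{c_1}\circ\cdots\circ L_{i_\ell}^{c_\ell}$.

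**Lemma 2.1.**

(a) *(Cf. [Li, §1].) The string data of $\mathcal B_w(\lambda)$ are the string data $a$ of $\mathcal B_w(\infty)$ with $c(\lambda,a)\in\mathbb N^\ell$. The element with datum $a$ is $L^{c(\lambda,a)}u_\lambda$ in $\mathcal B_w(\lambda)$, and $L^{c(0,a)}u_\infty$ in $\mathcal B_w(\infty)$.*

(b) *If $c\in\mathbb N^\ell$ vanishes on $K$, then $L^cu_\lambda\in\mathcal B^v(\lambda)$.*

(c) *If $\varphi_i(b)$ is finite, then $L_i^c(b\otimes b')=L_i^{c'}b\otimes L_i^cb'$, where*
$$c'=c-\langle\alpha_i^\vee,\operatorname{wt}b'\rangle+\max(0,\varphi_i(b')-c).$$

*Proof.* (a) Build the element from the right, using (F2). The element $b_k$ has $\varepsilon_{i_k}(b_k)=0$, so its weight gives $\varphi_{i_k}(b_k)=a_k+c_k(\lambda,a)$. Hence $\tilde f_{i_k}^{\,a_k}b_k\neq0$ exactly when $c_k(\lambda,a)\ge0$, and it then equals $L_{i_k}^{c_k(\lambda,a)}b_k$. In $\mathcal B(\infty)$ the computation is the same, with $\lambda=0$ and no sign condition.

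(b) Start with $u_\lambda\in\mathcal B^{v_\ell}(\lambda)$. For $k\notin K$, the operator $L_{i_k}^{c_k}$ preserves $\mathcal B^{v_k}(\lambda)=\mathcal B^{v_{k-1}}(\lambda)$. For $k\in K$, (F4) shows that the $i_k$-string through any element of $\mathcal B^{v_k}(\lambda)$ meets $\mathcal B^{v_{k-1}}(\lambda)$. So the bottom of that string, which is the output of $L_{i_k}^0$, lies in $\mathcal B^{v_{k-1}}(\lambda)$.

(c) If $\varphi_i(b')=-\infty$, this is immediate from (F1). Otherwise put $s=\max(0,\varphi_i(b)-\varepsilon_i(b'))$. Then $\varphi_i(b\otimes b')=\varphi_i(b')+s$. The first $s$ applications of $\tilde f_i$ act on $b$, and the later ones act on $b'$.

If $\varphi_i(b')\ge c$, then $b$ receives $s$ applications and $b'$ receives $\varphi_i(b')-c$. This agrees with the formula, since $c'=\varepsilon_i(b')$. If $\varphi_i(b')<c$, then all applications act on $b$, and their number is $\max(0,\varphi_i(b')+s-c)=\max(0,\varphi_i(b)-c')$. ∎

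### 2.3. The string valuation

Let $I_w,I^v\subset A$ be the sums of the annihilators of the $V_w(\lambda)$ and of the $V^v(\lambda)$. They are ideals, because $\iota(u_{x(\lambda+\mu)})=u_{x\lambda}\otimes u_{x\mu}$. By (F4), they are spanned by dual canonical basis vectors.

For $f\in A(\lambda)$ define the polynomial
$$P_f(t_1,\dots,t_\ell)=f\bigl(\exp(t_1F_{i_1})\cdots\exp(t_\ell F_{i_\ell})u_\lambda\bigr).$$
Then $P_{ff'}=P_fP_{f'}$, and $P_f=0$ for $f\in I_w$. For $b\in\mathcal B_w(\lambda)$, repeated use of (F3) shows that the lexicographically largest term of $P_{b^*}$ is $t^{\operatorname{str}(b)}$, with coefficient $1$. This gives the following observation of Kaveh [Kav].

**Lemma 2.2.** *If $f\in A(\lambda)\setminus I_w$, the leading term of $P_f$ is $\kappa\,t^{\operatorname{str}(b)}$. Here $b$ has the largest string datum in $\operatorname{supp}f\cap\mathcal B_w(\lambda)$, and $\kappa$ is the coefficient of $b^*$ in $f$.*

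## 3. Multiplication by an extremal coordinate

Put $p=u_{v\rho}^*\in A(\rho)$, so that $p^m=u_{mv\rho}^*$. For $b\in\mathcal B(\lambda)$ and $m\ge1$ put
$$b[m]=b\otimes u_{mv\rho}\in\mathcal B(\lambda)\otimes\mathcal B(m\rho).$$

**Lemma 3.1.** *We have $b\in\mathcal B^v(\lambda)$ if and only if $b[m]\in\mathcal B^v(\lambda+m\rho)$. In that case*
$$p^mb^*\equiv b[m]^*\pmod{I^v}.$$

*Proof.* Put $\mu=m\rho$. Work over $\mathbb Q(q)$, with the coproduct $F_i\mapsto F_i\otimes1+K_i\otimes F_i$ of [K1]. Let $\psi:V_q(\lambda+\mu)\to V_q(\lambda)$ be $\iota$ followed by taking the coefficient of $u_{v\mu}$ in the second factor.

The map $\psi$ preserves the integral forms and the crystal lattices. At $q=0$ it sends $b'\in\mathcal B(\lambda+\mu)$ to $b$ if $b'=b[m]$, and to $0$ if $b'$ is not of this form.

For $X\in U_q(\mathfrak n^-)$, the coproduct of $X$ is $X\otimes1$ plus terms that lower the weight of the second factor. Hence
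$$\psi(Xu_{v(\lambda+\mu)})=Xu_{v\lambda}.$$
So $\psi$ maps $V_q^v(\lambda+\mu)$ onto $V_q^v(\lambda)$, and on this subspace it commutes with the bar involution.

A bar-invariant vector lying in both the integral form and the crystal lattice is determined by its class at $q=0$ [K1]. Therefore, for $b'\in\mathcal B^v(\lambda+\mu)$, the vector $\psi\mathsf G(b')$ equals $\mathsf G(b)$ if $b'=b[m]$, and is $0$ otherwise. Since the image is exactly $V^v_q(\lambda)$, the first assertion follows. At $q=1$ the transpose of $\psi$ is multiplication by $p^m$, which gives the congruence. ∎

The congruence also shows that $b[m][m']=b[m+m']$ for $b\in\mathcal B^v(\lambda)$.

**Lemma 3.2.** *Let $\lambda$ be regular and let $b\otimes b'\in\mathcal B(\lambda+\mu)\subset\mathcal B(\lambda)\otimes\mathcal B(\mu)$. Then $b\otimes b'\in\mathcal B_w(\lambda+\mu)$ if and only if $b\in\mathcal B_w(\lambda)$.*

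*Proof.* By (F1), the first factor of $\tilde e_i^{\max}(b\otimes b')$ is $\tilde e_i^{\max}b$. So the procedure of §2.2, applied to $b\otimes b'$, ends at an element with first factor $b_\ell$.

Since $\lambda$ is regular, $\tilde f_i(u_\lambda\otimes u_\mu)=\tilde f_iu_\lambda\otimes u_\mu$ for every $i$. Hence $u_\lambda\otimes u_\mu$ is the only element of $\mathcal B(\lambda+\mu)$ with first factor $u_\lambda$. The procedure therefore ends at the highest element exactly when $b_\ell=u_\lambda$. ∎

Define a finite set and an ideal by
$$\mathcal B_w^v(\lambda)=\{b\in\mathcal B^v(\lambda):b[1]\in\mathcal B_w(\lambda+\rho)\},\qquad J=\{f\in A:pf\in I_w+I^v\}.$$
The two lemmas have the following consequences.

* The ideal $J$ is spanned by the $b^*$ with $b\notin\mathcal B_w^v(\lambda)$.
* For any $m\ge1$, an element $b\in\mathcal B^v(\lambda)$ lies in $\mathcal B_w^v(\lambda)$ if and only if $b[m]\in\mathcal B_w(\lambda+m\rho)$. (Apply Lemma 3.2 to the regular weight $\lambda+\rho$.)
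* For regular $\lambda$, we have $\mathcal B_w^v(\lambda)=\mathcal B_w(\lambda)\cap\mathcal B^v(\lambda)$ and $J(\lambda)=I_w(\lambda)+I^v(\lambda)$.

For singular $\lambda$, the set $\mathcal B_w^v(\lambda)$ can be smaller than $\mathcal B_w(\lambda)\cap\mathcal B^v(\lambda)$.

## 4. Invariant lifts and the valuation

For $x\in W$, let $\mathfrak n_x$ be the sum of the root spaces $\mathfrak g_\beta$ with $\beta>0$ and $x^{-1}\beta<0$. It is a Lie algebra of dimension $\ell(x)$, and all its roots are real.

A *lift of level $m\ge1$* of $f\in A(\lambda)$ is an element $\hat f\in A(\lambda+m\rho)$ such that
$$\hat f\cdot\mathfrak n_v=0,\qquad \hat f\equiv p^mf\pmod{I^v}.$$
A product of lifts is a lift of the product.

**Lemma 4.1.** *We have $p\cdot\mathfrak n_v=0$, and every $f\in A(\lambda)$ has a lift.*

*Proof.* List the roots $\beta_1,\dots,\beta_s$ of $\mathfrak n_v$ so that the heights of the positive roots $-v^{-1}\beta_j$ are nonincreasing. Let $D_j$ be the right action of a root vector $E_{\beta_j}$. It is a locally nilpotent derivation of $A$. For $j<k$, the commutator $[D_j,D_k]$ is a linear combination of the $D_l$ with $l<j$.

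The functional $D_jp$ is supported on the weight $v\rho-\beta_j$. This weight is $W$-conjugate to $\rho-v^{-1}\beta_j$, which is not a weight of $V(\rho)$. So $D_jp=0$.

Since $\langle\beta_k^\vee,v\rho\rangle<0$, we have $E_{\beta_k}u_{v\rho}\ne0$. Hence there is $\sigma_k\in A(\rho)$, supported on the weight $v\rho+\beta_k$, with $D_k\sigma_k=p$. The weights of $V^v(\rho)$ lie in $v\rho-Q^+$, so $\sigma_k\in I^v$.

For $j<k$, the functional $D_j\sigma_k$ is supported on a weight conjugate to $\rho+v^{-1}(\beta_k-\beta_j)$. The element $v^{-1}(\beta_k-\beta_j)$ is nonzero and has nonnegative height. So this is not a weight of $V(\rho)$, and $D_j\sigma_k=0$.

We now apply the usual slice projection for a locally nilpotent derivation. Suppose that a homogeneous $f'$ is killed by $D_1,\dots,D_{k-1}$. Choose $N$ with $D_k^{N+1}f'=0$, and put
$$f''=\sum_{n=0}^N\frac{(-\sigma_k)^n\,p^{N-n}}{n!}\,D_k^nf'.$$
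Then $f''$ is homogeneous, $f''\equiv p^Nf'\pmod{I^v}$, and $D_kf''=0$ by telescoping. The common kernel of $D_1,\dots,D_{k-1}$ is a $D_k$-stable subalgebra containing $p$, $\sigma_k$ and $f'$, so it contains $f''$. Starting from $pf$ and taking $k=1,\dots,s$ in turn gives a lift. ∎

**Lemma 4.2.** *Let $f\in A(\lambda)$ satisfy $f\cdot\mathfrak n_v=0$ and $P_f\ne0$. If $a$ is the leading exponent of $P_f$, then $c_k(\lambda,a)=0$ for all $k\in K$.*

*Proof.* The weight components of $f$ are also killed by $\mathfrak n_v$, so we may assume that $f$ is supported on the weight $\lambda-\alpha(a)$.

Let $V_k=V_{s_{i_{k+1}}\cdots s_{i_\ell}}(\lambda)$. These spaces are finite-dimensional and $\mathfrak n^+$-stable, and $V_{k-1}=\sum_nF_{i_k}^nV_k$. Define
$$f_0=f|_{V_0},\qquad f_k=(f_{k-1}\cdot F_{i_k}^{a_k})|_{V_k}.$$
By the definition of the leading exponent, $f_k\ne0$, and $f_{k-1}\cdot F_{i_k}^n$ vanishes on $V_k$ for all $n>a_k$. Hence $f_{k-1}\cdot F_{i_k}^{a_k+1}=0$ on all of $V_{k-1}$.

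We show by induction that $f_k\cdot\mathfrak n_{v_k}=0$, and obtain the equations along the way. Write $i=i_k$ and $x=v_{k-1}$.

*Case $k\notin K$.* Here $x^{-1}\alpha_i>0$. Let $\beta$ be a root of $\mathfrak n_x$, so that $\beta\ne\alpha_i$. If $\beta-\alpha_i$ is a root, then it is positive and $x^{-1}(\beta-\alpha_i)<0$. Thus $[F_i,\mathfrak n_x]\subset\mathfrak n_x$. So $f_{k-1}\cdot F_i^{a_k}$ is killed by $\mathfrak n_x=\mathfrak n_{v_k}$, and so is its restriction $f_k$.

*Case $k\in K$.* Here $E_i\in\mathfrak n_x$, so $f_{k-1}\cdot E_i=0$. Thus $f_{k-1}$ is an extremal vector of a simple $\mathfrak{sl}_2$-submodule of $V_{k-1}^*$ of dimension $a_k+1$. It is supported on the weight $\lambda-\sum_{j\ge k}a_j\alpha_{i_j}$. Therefore
$$-a_k=\Bigl\langle\alpha_i^\vee,\ \lambda-\sum_{j\ge k}a_j\alpha_{i_j}\Bigr\rangle=c_k(\lambda,a)-a_k,$$
and $c_k(\lambda,a)=0$. Moreover, $f_{k-1}\cdot F_i^{a_k}$ is proportional to $f_{k-1}\circ\dot s_i$, where $\dot s_i\in SL_2$ represents $s_i$. Since $\operatorname{Ad}(\dot s_i)\mathfrak n_{s_ix}\subset\mathfrak n_x$, this functional is killed by $\mathfrak n_{s_ix}=\mathfrak n_{v_k}$. ∎

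**Proposition 4.3.** *There are injective maps $\nu:\mathcal B_w^v(\lambda)\to\mathbb Z^\ell$ such that*
$$\operatorname{str}(b[m])=\nu(b)+mr\quad\text{for all large }m.\tag{3}$$
*They satisfy $\operatorname{wt}b=\lambda-\alpha(\nu(b))$ and $c_k(\lambda,\nu(b))=0$ for $k\in K$. The basis $\theta_{\lambda,\nu(b)}=b^*+J$ of $A/J$ satisfies (2). In particular, $J$ is prime.*

*Proof.* Let $\hat f$ be a lift of level $m$ of $f\in A(\lambda)$. By §3, the elements of $\operatorname{supp}\hat f$ lying in both $\mathcal B_w(\lambda+m\rho)$ and $\mathcal B^v(\lambda+m\rho)$ are exactly the $b[m]$ with $b\in\operatorname{supp}f\cap\mathcal B_w^v(\lambda)$. The coefficient of $b[m]^*$ in $\hat f$ is that of $b^*$ in $f$.

Suppose $P_{\hat f}\ne0$, and consider the element of $\operatorname{supp}\hat f\cap\mathcal B_w(\lambda+m\rho)$ that gives the leading term in Lemma 2.2. By Lemma 4.2 and Lemma 2.1(a),(b), this element lies in $\mathcal B^v(\lambda+m\rho)$. We conclude:

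> (∗) $P_{\hat f}\ne0$ if and only if $f\notin J$. In that case the leading term of $P_{\hat f}$ is $\kappa\,t^{\operatorname{str}(b[m])}$, where $b$ maximizes $\operatorname{str}(b[m])$ on $\operatorname{supp}f\cap\mathcal B_w^v(\lambda)$, and $\kappa$ is the coefficient of $b^*$ in $f$.

Take $f=b^*$ with $b\in\mathcal B_w^v(\lambda)$, and a lift $\hat f$ of level $m_0$. For $m\ge m_0$, the element $p^{m-m_0}\hat f$ is a lift of level $m$. The leading term of $P_p$ is $t^r$, so (∗) gives
$$\operatorname{str}(b[m])=\operatorname{str}(b[m_0])+(m-m_0)r .$$
Thus (3) defines $\nu(b)$. The map $\nu$ is injective because $b\mapsto b[m]$ and $\operatorname{str}$ are injective. The formulas for $\operatorname{wt}b$ and $c_k$ follow from (1) and Lemma 4.2.

Now let $b\in\mathcal B_w^v(\lambda)$ and $b'\in\mathcal B_w^v(\mu)$. Choose lifts of $b^*$ and $b'^*$ of large levels $m$ and $m'$. Their product is a lift of $b^*b'^*$, and its polynomial has leading term $t^{\nu(b)+\nu(b')+(m+m')r}$. By (∗) and (3), the largest value of $\nu$ occurring in $b^*b'^*$ modulo $J$ is $\nu(b)+\nu(b')$, and it occurs with coefficient $1$. This is (2). Comparing leading terms in (2) shows that $A/J$ is a domain. ∎

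**Lemma 4.4.** *We have $R=A/J$.*

*Proof.* Let $\lambda$ be regular. We use two standard facts [Ku, Chs. 7–8]. First, $\bigoplus_nA(n\lambda)/I_w(n\lambda)$ is the homogeneous coordinate ring of $X_w\subset\mathbb P(V_w(\lambda))$. Second, $u_{x\lambda}\in V^v(\lambda)$ if and only if $x\ge v$, so the zero set of $I^v(\lambda)$ is $X^v$.

By §3 and Proposition 4.3, $\bigoplus_nJ(n\lambda)/I_w(n\lambda)$ is therefore a prime ideal with zero set $X_w^v$. By the Nullstellensatz, $X_w^v$ is irreducible and $J(\lambda)$ consists of the sections vanishing on it.

Now let $\lambda$ be arbitrary and $f\in A(\lambda)$. The section $p$ does not vanish at $vB\in X_w^v$. So $f$ vanishes on $X_w^v$ if and only if $pf$ does. As $\lambda+\rho$ is regular, this means $pf\in J$. Since $J$ is prime and $p\notin J$, this is equivalent to $f\in J$. ∎

It remains to find the image of $\nu$.

## 5. A trail formula

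**Proposition 5.1.** *For every $c\in\mathbb Z^\ell$ and every $i$,*
$$\langle\varpi_i^\vee,\operatorname{wt}L^cu_\infty\rangle=\min\{n_\pi(c):\pi\text{ a trail of type }i\}.$$

*Proof.* We compute the order of vanishing of one matrix coefficient in two ways.

*Step 1: the crystal computation.* Iterating (F5) gives a strict embedding
$$\mathcal B(\infty)\to\mathcal B(\infty)\otimes\mathcal E_{i_1}\otimes\cdots\otimes\mathcal E_{i_\ell},\qquad u_\infty\mapsto u_\infty\otimes(0)_{i_1}\otimes\cdots\otimes(0)_{i_\ell}.$$
In computing $L^cu_\infty$, the operator $L_{i_k}^{c_k}$ changes only the elementary factors in positions $\ge k$. Indeed, by descending induction, the factors up to position $k$ are unchanged when it is applied. So the part to the left of position $k$ has $\varphi_{i_k}=0$, and the remaining part has $\varepsilon_{i_k}\ge0$. Thus
$$L^cu_\infty\mapsto u_\infty\otimes(x_1)_{i_1}\otimes\cdots\otimes(x_\ell)_{i_\ell}$$
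for some integers $x_k$, and the left side of the formula is $\sum_{i_k=i}x_k$.

By Lemma 2.1(c), the $x_k$ are found by passing each operator through the factors from right to left. When $L_h^c$ passes $(x)_j$, the pair $(x,c)$ becomes
$$\bigl(\min(x,c),\ c-x-\min(x,c)\bigr)\ \text{ if }h=j,\qquad \bigl(x,\ c-\langle\alpha_h^\vee,\alpha_j\rangle x\bigr)\ \text{ if }h\ne j.\tag{4}$$

*Step 2: lifting.* Extend the real form of the $\mathfrak g^\vee$-module generated by $\xi=\xi_i$ to the field $\mathbb R((\tau))$. Put $y_j(t)=\exp(t\check F_j)$. Let $Z_j(z)$ be the action of $\begin{pmatrix}z&1\\0&z^{-1}\end{pmatrix}$ through the $j$-th copy of $SL_2$. Thus $Z_j(z)$ is $\exp(z^{-1}\check E_j)$ followed by multiplication by $z^{\langle\gamma,\alpha_j\rangle}$ on each weight space of weight $\gamma$.

A $2\times2$ matrix computation, and the relation $[\check E_j,\check F_h]=0$ for $h\ne j$, give
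$$Z_j(z)\,y_j(t)=y_j\Bigl(\frac{t}{z(z+t)}\Bigr)Z_j(z+t),\qquad Z_j(z)\,y_h(t)=y_h\bigl(t\,z^{-\langle\alpha_h^\vee,\alpha_j\rangle}\bigr)Z_j(z).\tag{5}$$
Call a Laurent series positive if its lowest coefficient is positive. Positive series are closed under sums, products and quotients. The order $\operatorname{ord}$ at $\tau=0$ turns these operations into minima, sums and differences. So, for positive $z$ and $t$, the rules (5) act on $(\operatorname{ord}z,\operatorname{ord}t)$ exactly as (4) does.

Choose real numbers $z_k,\zeta_k>0$. Put $g=Z_{i_1}(z_1)\cdots Z_{i_\ell}(z_\ell)$ and
$$M=\bigl(\xi,\ g\,y_{i_\ell}(\zeta_\ell\tau^{c_\ell})\cdots y_{i_1}(\zeta_1\tau^{c_1})\,\xi\bigr),$$
where $(\ ,\ )$ is the contravariant form with $(\xi,\xi)=1$. Move the $y$'s to the left of $g$ using (5). This replaces each $z_k$ by a positive series $z_k'$ of order $x_k$. The $y$'s on the left do not affect the pairing with $\xi$, and $Z_j(z)\xi=z^{\delta_{ij}}\xi$. Hence
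$$M=\prod_{i_k=i}z_k',\qquad \operatorname{ord}M=\sum_{i_k=i}x_k .$$

*Step 3: expansion in trails.* Put $\eta_n=\check F_{i_\ell}^{(n_\ell)}\cdots\check F_{i_1}^{(n_1)}\xi$, with divided powers. Then
$$M=\sum_{\pi=(i,n)}\zeta^n\,\tau^{n_\pi(c)}\,(\xi,g\eta_n).$$
Move the torus factors of $g$ to the left. This shows that $(\xi,g\eta_n)$ is a positive multiple of $\sum_{n'}s^{n'}(\eta_{n'},\eta_n)$, where $s_k$ is $z_k^{-1}$ times a Laurent monomial in $z_{k+1},\dots,z_\ell$. The map $z\mapsto s$ is a bijection of $\mathbb R_{>0}^\ell$.

The contravariant form is positive definite [Kac, Thm. 11.7]. So for a trail, the coefficient $(\eta_n,\eta_n)$ of $s^n$ is nonzero. We can therefore choose $z$ so that $(\xi,g\eta_n)\ne0$ for every trail of type $i$. For generic $\zeta$ the lowest terms of $M$ then do not cancel, and $\operatorname{ord}M=\min_\pi n_\pi(c)$. ∎

In finite type, a description of the string cone by trails is due to Berenstein and Zelevinsky [BZ]. We need the following version.

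**Corollary 5.2.** *A vector $a\in\mathbb Z^\ell$ is the string datum of an element of $\mathcal B_w(\infty)$ if and only if $d_\pi(a)\ge0$ for all trails $\pi$.*

*Proof.* Put $c=c(0,a)$. If $a$ is a string datum, then $L^cu_\infty$ has weight $-\alpha(a)$ by Lemma 2.1(a). Proposition 5.1 then gives the inequalities.

Conversely, assume the inequalities. In computing $L^cu_\infty$, let $b_k$ be the element to which $L_{i_k}^{c_k}$ is applied, and let $a_k'$ be the number of operators $\tilde f_{i_k}$ that it applies. The inequality $a'_k\ge\varphi_{i_k}(b_k)-c_k$ reads
$$c_k-c_k(0,a')\ \ge\ \varepsilon_{i_k}(b_k)\ \ge\ 0.\tag{6}$$

Let $\delta_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$, a positive root. Let $\pi_i$ be the trail of type $i$ that passes through the extremal weights $s_{i_k}\cdots s_{i_1}\varpi_i^\vee$. Its exponents are $n_k=\langle\varpi_i^\vee,\delta_k\rangle$. For any trail of type $i$, the coefficient of $a_k$ in $d_\pi$ is
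$$\Bigl\langle\varpi_i^\vee-\sum_{j<k}n_j\alpha_{i_j}^\vee,\ \alpha_{i_k}\Bigr\rangle-n_k .$$
Hence $d_{\pi_i}$ is identically zero.

The hypothesis therefore says that $\pi_i$ minimizes $n_\pi(c)$ among trails of type $i$. By Proposition 5.1 and the identity $d_{\pi_i}(a')=0$,
$$n_{\pi_i}(c)=-\langle\varpi_i^\vee,\alpha(a')\rangle=n_{\pi_i}(c(0,a')).$$
Summing over $i$ gives $\sum_k\operatorname{ht}(\delta_k)\,\bigl(c_k-c_k(0,a')\bigr)=0$. By (6), we get $c=c(0,a')$ and $\varepsilon_{i_k}(b_k)=0$ for all $k$. The first equality gives $a=a'$, and the second says that $a'$ is the string datum of $L^cu_\infty$. ∎

In particular $d_\pi(r)\ge0$ for every trail, so $d_\pi(r)>0$ when $\pi$ is not tight.

## 6. Proof of Theorem A

By Proposition 4.3 and Lemma 4.4, it suffices to prove that
$$\nu(\mathcal B_w^v(\lambda))=\Delta(\lambda)\cap\mathbb Z^\ell .$$

Let $a\in\mathbb Z^\ell$. Suppose that $a+mr$ is the string datum of an element
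$$b\otimes b'\in\mathcal B_w(\lambda+m\rho)\subset\mathcal B(\lambda)\otimes\mathcal B(m\rho).$$
Put $c'=c(\lambda,a)+m\,c(\rho,r)$. By Lemma 2.1(a),(c), we have $c'\in\mathbb N^\ell$ and
$$b\otimes b'=L^{c'}(u_\lambda\otimes u_{m\rho}),\qquad b'=L^{c'}u_{m\rho}.\tag{7}$$
By (F2), $b'$ is the image of $L^{c''}u_\infty$, where
$$c''=c'-(m,\dots,m)=c(\lambda,a)+m\,c(0,r).$$
Apply Proposition 5.1 to $c''$. Using $v\rho=\rho-\alpha(r)$ and the definition of $d_\pi$, we obtain
$$\langle\varpi_i^\vee,\ \operatorname{wt}b'-mv\rho\rangle=\min_{\pi\text{ of type }i}\bigl(n_\pi(c(\lambda,a))+m\,d_\pi(r)\bigr).\tag{8}$$

**Every value lies in $\Delta(\lambda)$.** Let $a=\nu(b)$. The equations $c_k(\lambda,a)=0$ for $k\in K$ hold by Proposition 4.3. For large $m$ we have $a+mr=\operatorname{str}(b[m])$. If $\pi$ is tight, Corollary 5.2 gives $d_\pi(a)=d_\pi(a+mr)\ge0$. The second factor of $b[m]$ is $u_{mv\rho}$, so the left side of (8) vanishes. Hence $n_\pi(c(\lambda,a))\ge0$ for tight $\pi$.

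**Every lattice point is a value.** Let $a\in\Delta(\lambda)\cap\mathbb Z^\ell$. Choose $m$ so large that the following hold.

* Equation (3) holds for every element of the finite set $\mathcal B_w^v(\lambda)$.
* For all trails, $d_\pi(a+mr)\ge0$ and $n_\pi(c(\lambda,a))+m\,d_\pi(r)\ge0$. For tight trails this is the hypothesis, and for the others $d_\pi(r)>0$.
* The vector $c'=c(\lambda,a)+m\,c(\rho,r)$ is nonnegative and vanishes on $K$. This is possible by (1).

By Corollary 5.2 and Lemma 2.1(a), $a+mr$ is the string datum of some $b\otimes b'\in\mathcal B_w(\lambda+m\rho)$. By (7) and Lemma 2.1(b),
$$b\otimes b'\in\mathcal B^v(\lambda+m\rho),\qquad b'\in\mathcal B^v(m\rho).$$
The second inclusion gives $\operatorname{wt}b'\in mv\rho-Q^+$, while (8) gives $\operatorname{wt}b'\in mv\rho+Q^+$. So $\operatorname{wt}b'=mv\rho$. This weight has multiplicity one, so $b'=u_{mv\rho}$.

Thus $b[m]$ lies in $\mathcal B_w(\lambda+m\rho)\cap\mathcal B^v(\lambda+m\rho)$. By §3 we have $b\in\mathcal B_w^v(\lambda)$, and (3) gives $\nu(b)=a$. ∎

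For regular $\lambda$ in finite type, $\nu$ therefore puts the lattice points of Morier-Genoud's union of faces in weight-preserving bijection with the lattice points of a single convex polytope.

## 7. Proof of Theorem B

### 7.1. Smaller Richardson varieties

Let $v\le v'\le w'\le w$, and let $J'\subset R$ be the ideal of $X_{w'}^{v'}$. By §3 and Lemma 4.4, applied to $(v',w')$, this ideal is spanned by the $\theta_\gamma$ with $\gamma\notin\Gamma'$, where
$$\Gamma'=\{(\lambda,\nu(b)):b\in\mathcal B_{w'}^{v'}(\lambda)\}\subset\Gamma .$$
Here $\nu$ is still the map attached to $(v,w)$.

**Lemma 7.1.** *The set $\Gamma\setminus\Gamma'$ is an ideal of the semigroup $\Gamma$, and $\Gamma'$ is a union of faces of $\Gamma$.*

*Proof.* If $\gamma\notin\Gamma'$ and $\delta\in\Gamma$, then $\theta_\gamma\theta_\delta\in J'$. By (2), $\theta_{\gamma+\delta}$ occurs in this product, so $\gamma+\delta\notin\Gamma'$.

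Next we show that $n\Gamma'\subset\Gamma'$ for $n\ge1$. The map $S_n$ of (F6) multiplies string data by $n$. By the tensor product rule, it acts factor by factor on $\mathcal B(\lambda+\mu)\subset\mathcal B(\lambda)\otimes\mathcal B(\mu)$.

Let $b\in\mathcal B_w^v(\lambda)$. By §6 there is $b'\in\mathcal B_w^v(n\lambda)$ with $\nu(b')=n\nu(b)$. For large $m$, the elements $b'[nm]$ and $S_n(b[m])=(S_nb)[nm]$ of $\mathcal B_w(n\lambda+nm\rho)$ have the same string datum. Hence $b'=S_nb$. So
$$S_n\mathcal B_w^v(\lambda)\subset\mathcal B_w^v(n\lambda),\qquad \nu(S_nb)=n\nu(b).$$
The inclusion holds equally for $(v',w')$. Together with the equality for $(v,w)$, it gives $n\Gamma'\subset\Gamma'$.

We finish as in [MG, Lemma 3.6]. Suppose that $\gamma\in\Gamma'$ lies in the relative interior of a face, and that $\delta\in\Gamma$ lies in that face. Then $n\gamma-\delta\in\Gamma$ for large $n$. Since $n\gamma\in\Gamma'$ and $\Gamma\setminus\Gamma'$ is an ideal, $\delta\in\Gamma'$. ∎

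### 7.2. The family

We use the Rees construction of [Ca, AB], keeping track of the subvarieties. Put $R_{\mathbb Z}=\bigoplus_{\gamma\in\Gamma}\mathbb Z\theta_\gamma$.

Choose nonzero generators $\gamma_1,\dots,\gamma_N$ of $\Gamma$ that include generators of each of the finitely many ideals $\Gamma\setminus\Gamma'$. For $k\in\mathbb N^N$ put $\theta^k=\prod_j\theta_{\gamma_j}^{k_j}$ and $\gamma(k)=\sum_jk_j\gamma_j$. By (2), $\theta^k$ is $\theta_{\gamma(k)}$ plus lower terms. Each $R_{\mathbb Z}(\lambda)$ has finite rank, so induction shows that the $\theta^k$ span $R_{\mathbb Z}$.

The relations among the chosen generators of $\mathbb Z[\Gamma]$ are generated by finitely many binomials, given by pairs $(k,k')$ with $\gamma(k)=\gamma(k')$. For each pair, write $\theta^k-\theta^{k'}$ as an integer combination of monomials $\theta^{k''}$, where $\gamma(k'')$ has the same $\lambda$-component as $\gamma(k)$ and a lexicographically smaller $a$-component.

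Only finitely many comparisons occur. So there is an integral linear form $\omega$ with $\omega(\gamma(k''))<\omega(\gamma(k))$ in all of them. Adding a large multiple of $\sum_i\lambda_i$, we may also assume that $\omega(\gamma_j)>0$ for all $j$.

Let $R_{\le n}$ be the $\mathbb Z$-span of the $\theta^k$ with $\omega(\gamma(k))\le n$. This is a ring filtration, compatible with the gradings by $\Lambda^+$ and by $T$-weights. The binomial relations hold in the associated graded ring, so there is a surjection
$$\mathbb Z[\Gamma]\to\operatorname{gr}R_{\mathbb Z}.$$
In each degree $\lambda$, the source is free and the target has the same finite rank, by Theorem A. Hence the surjection is an isomorphism.

The ideal $\operatorname{gr}(J'\cap R_{\mathbb Z})$ contains the monomial of each $\gamma_j\notin\Gamma'$, so it contains $\mathbb Z[\Gamma\setminus\Gamma']$. In each degree, the latter is a direct summand of $\mathbb Z[\Gamma]$ with the same rank as the former. So the two ideals are equal.

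The Rees algebra $\mathcal R=\bigoplus_{n\ge0}R_{\le n}t^n$ is generated over $\mathbb Z[t]$ by the elements $\theta_{\gamma_j}t^{\omega(\gamma_j)}$. It is free over $\mathbb Z[t]$, because $\operatorname{gr}R_{\mathbb Z}$ is free over $\mathbb Z$. It satisfies
$$\mathcal R/t\mathcal R=\mathbb Z[\Gamma],\qquad \mathcal R[t^{-1}]=R_{\mathbb Z}[t^{\pm1}].$$
Likewise, the Rees algebra of the quotient filtration on $R_{\mathbb Z}/(J'\cap R_{\mathbb Z})$ is a $\mathbb Z[t]$-free quotient of $\mathcal R$. Its special fibre is $\mathbb Z[\Gamma]/\mathbb Z[\Gamma\setminus\Gamma']$. By Lemma 7.1, this is the reduced coordinate ring of a union of toric strata.

Now keep only the degrees in $\mathbb N\lambda$. The resulting algebras are still finitely generated, by Gordan's lemma. The ring $\bigoplus_nR(n\lambda)$ is generated in degree one, because $V_w(n\lambda)$ embeds in $V_w(\lambda)^{\otimes n}$. It is therefore the homogeneous coordinate ring of $\Pi_w^v(\lambda)$, and the same holds for $(v',w')$.

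Taking $\operatorname{Proj}$ gives the required family and subfamilies. Over $\mathbb C$, the special fibre is
$$\operatorname{Proj}\ \mathbb C\bigl[\{(n,a):n\in\mathbb N,\ a\in n\Delta(\lambda)\cap\mathbb Z^\ell\}\bigr].$$
The semigroup is finitely generated and saturated, so this is the irreducible normal toric variety of $\Delta(\lambda)$. ∎

**Corollary 7.2.** *In every symmetrizable Kac–Moody type, $\Pi_w^v(\lambda)$ is projectively normal and arithmetically Cohen–Macaulay. Its Hilbert function is $n\mapsto\#(n\Delta(\lambda)\cap\mathbb Z^\ell)$.*

*Proof.* The coordinate ring of the special fibre is normal, and it is Cohen–Macaulay by Hochster's theorem [Ho]. Both properties pass from the associated graded ring to the filtered ring. The Hilbert function is given by Theorem A. ∎

In finite type, the normality and Cohen–Macaulay statements were already known; see [KLS].
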